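\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lo}{\mathsf{P}_{\rm lo}}
\newcommand{\hi}{\mathsf{P}_{\rm hi}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Quasilinear normal form on domains with boundary]{Quasilinear normal form and almost global existence for Klein--Gordon equations on domains with boundary}
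\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Hamiltonian Klein--Gordon equations with Dirichlet boundary conditions. For almost every mass and every $r$, we prove that sufficiently smooth solutions of size $\eps$ exist and remain of size $\eps$ for times $\eps^{-r}$. The result covers semilinear and Kirchhoff-type equations on any smooth compact manifold with boundary, in any dimension, and general quasilinear equations on an interval. We assume no symmetry of the nonlinearity, so the eigenfunction expansion of a smooth solution decays slowly and the usual Galerkin truncation is not available. We replace it by an approximately invariant manifold, along which we perform a quasilinear normal form.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a compact connected Riemannian manifold of dimension $d\geq1$ with smooth nonempty boundary, for instance the closure of a smooth bounded domain of $\R^d$. This paper deals with small real solutions of
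\begin{equation}\label{KG}
\partial_{tt}u-\Delta u+mu+g(u)=0,\qquad u|_{\partial M}=0,\qquad m>0,
\end{equation}
for two families of Hamiltonian nonlinearities.
\begin{itemize}
\item[{\bf(A)}] \emph{Semilinear and Kirchhoff-type equations.} The manifold is arbitrary and
$$g(u)=\Big(1-\varphi\Big(\int_M|\nabla u|^2dx\Big)\Big)\Delta u+F_u(x,u),$$
where $\varphi$ and $F$ are smooth, $\varphi(0)=1$ and $F=O(u^3)$.
\item[{\bf(B)}] \emph{Quasilinear strings.} Here $M=[0,\pi]$ and
$$g(u)=F_u(x,u,u_x)-\partial_x\big[F_p(x,u,u_x)\big],$$
where $F(x,u,p)$ is smooth and $F=O(|u|^3+|p|^3)$.
\end{itemize}
In (A), the choice $\varphi\equiv1$ gives the semilinear equation, while $\varphi(Q)=1+Q$ and $\varphi(Q)=(1+cQ)^{-2}$ give the Kirchhoff and Kirchhoff--Poho\v{z}aev tensions.

Without boundary, almost global existence is known for semilinear equations on every compact manifold \cite{BBGI}, and for quasilinear equations on the circle \cite{D12}. It is worth recalling why the boundary is an obstacle. Birkhoff normal form arguments use that a smooth function has rapidly decaying coefficients in the basis of eigenfunctions, so that terms with several high modes are negligible. Now take a smooth solution of $u_{tt}-u_{xx}+mu+u^2=0$ on $[0,\pi]$. At the endpoints the equation forces $u_{xxxx}=2u_x^2$. Hence the sine coefficients of $u$ decay in general only like $k^{-5}$, however smooth $u$ is. On an interval one can avoid this by a parity assumption on the nonlinearity \cite{BG}. On a general domain there is no such assumption to make.

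Our aim is to remove this obstacle. We work around a curved finite-dimensional manifold, which carries the slowly decaying tail created by the boundary. For the highest-order quasilinear terms we adapt the scheme that Haus and Marrocco \cite{HM} apply to the Kirchhoff--Poho\v{z}aev equation, and that goes back to \cite{BH,D12}: one block-diagonalizes the system, and then shows that the terms surviving the normal form do not contribute to the energy estimates.

\subsection{Main results}
We write $\bu=(u,\dt u)$ and, for integer $s$,
$$\|(u,v)\|_s:=\|u\|_{H^s(M)}+\|v\|_{H^{s-1}(M)},\qquad s_*:=d+8.$$
For a datum $\bu_0\in H^s\times H^{s-1}$, the equation determines the functions $\dt^ju(0)$, $j\leq s$. The datum is \emph{compatible} if they vanish on $\partial M$ for $j\leq s-1$. This condition is necessary for the solution to belong to
$$X^s(I):=\bigcap_{j=0}^sC^j\big(I,H^{s-j}(M)\big).$$
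It holds, for example, for data supported in the interior of $M$. Our main result is the following.

\begin{theorem}\label{main}
Assume {\rm(A)} or {\rm(B)}. For almost every $m>0$, every $r\geq1$ and every integer $s_1\geq s_*$ there is $s_0$ such that, for every integer $s\geq s_0$, there are $\eps_0,C>0$ with the following property. If $\bu_0\in H^s\times H^{s-1}$ is compatible and
$$\|\bu_0\|_s\leq1,\qquad 0<\eps:=\|\bu_0\|_{s_1}\leq\eps_0,$$
then \eqref{KG} has a unique solution $u\in X^s([-\eps^{-r},\eps^{-r}])$ with $\bu(0)=\bu_0$, and
$$\|\bu(t)\|_{s_1}\leq C\eps\qquad\text{for }|t|\leq\eps^{-r}.$$
\end{theorem}

\begin{remark}
The exceptional set of masses depends only on $M$. The mass is used only through the conclusion of Lemma \ref{NR}.
\end{remark}

\begin{remark}
As in \cite{BBGI}, the norm that remains of size $\eps$ is the one of index $s_1$. We do not claim that the norm of index $s$ stays bounded uniformly in $\eps$. We also do not treat general quasilinear terms in dimension $d\geq2$.
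\end{remark}

\medskip
\noindent{\bf Stability of the superactions:}\\
Let $0<\lambda_1\leq\lambda_2\leq\dots$ be the Dirichlet eigenvalues of $-\Delta$, with real orthonormal eigenfunctions $e_k$, and set $\omega_k:=\sqrt{\lambda_k+m}$. We split the indices into \emph{clusters} of consecutive integers, putting $k$ and $k+1$ together when $\lambda_{k+1}-\lambda_k<k^{-2}$. The eigenvalues in one cluster differ by less than $2$, so clusters are finite. The superaction of a cluster $\cC$ is
$$J_\cC(u,v):=\frac12\sum_{k\in\cC}\Big(\omega_k\langle u,e_k\rangle^2+\omega_k^{-1}\langle v,e_k\rangle^2\Big).$$

\begin{corollary}\label{cor}
The solutions of Theorem \ref{main} satisfy
$$\sum_\cC\big|J_\cC(\bu(t))-J_\cC(\bu_0)\big|\leq\eps^{5/2}\qquad\text{for }|t|\leq\eps^{-r}.$$
\end{corollary}
On an interval each cluster is a single mode, so that all the linear actions are stable.

\subsection{Historical background}
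The first almost global existence results for semilinear Klein--Gordon equations are due to Bambusi \cite{B03} and Bambusi--Gr\'ebert \cite{BG}, in one space dimension. They were extended to Zoll manifolds in \cite{BDGS}. On other manifolds only weaker small divisor estimates are available \cite{DS,DI}. Bernier, Faou and Gr\'ebert \cite{BFG} showed on tori that these suffice if one accepts a loss of regularity. Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI} then treated all compact manifolds without boundary. Theirs is the closest earlier result, and our statement is modelled on it.

Concerning quasilinear equations, Delort proved almost global existence on the circle and on spheres \cite{D12,D15}, and Berti and Delort treated periodic gravity-capillary waves \cite{BD}. Shorter time scales on higher-dimensional tori are reached in \cite{FGI}. For the massless Kirchhoff equation on tori, Baldi and Haus \cite{BH} obtained the lifespan $\eps^{-4}$, and the second normal form step of \cite{HM} gives $\eps^{-6}$ for the Poho\v{z}aev tension in dimension one. Examples of blow-up for Kirchhoff-type equations were given recently by Ghisi and Gobbino \cite{GG}.

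In the presence of a boundary, Bernier and Gr\'ebert \cite{BeG} developed a normal form in the energy space. It controls the low modes of certain semilinear equations whose small solutions are global by energy conservation. To our knowledge, Theorem \ref{main} is the first normal form result giving almost global existence and high Sobolev bounds on a general domain with boundary. It also appears to be the first for a quasilinear string with fixed ends and no parity assumption.

\subsection{Strategy of the proof}
We cut the spectrum at a frequency $N=\eps^{-\delta}$ and denote by $y$ the low modes.

\medskip
\noindent{\bf Slow manifold.}
We construct a graph $y\mapsto Z(y)$ that is invariant to all orders. Its Taylor coefficients solve elliptic boundary value problems, so they are smooth, although their eigenfunction expansions decay slowly. The key point is that every smooth compatible datum is extremely close to this graph. Indeed, the deviation $\zeta=\bu-Z(y)$ contains only frequencies above $N$, while many of its time derivatives are bounded by one fixed power of $N$.

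\medskip
\noindent{\bf Block diagonalization.}
Along the graph we decouple the high positive frequencies from all the others. We do not normalize the remaining diagonal block. By the Hamiltonian structure it does not contribute to the estimate of $\zeta$ in a weak norm.

\medskip
\noindent{\bf Two normal forms.}
The first one conserves the superactions of $y$. The second one acts on the highest-order terms of the equation for $\dt^ju$, and shows that a fixed high Sobolev norm grows at most polynomially. Interpolation with the weak bound on $\zeta$ closes the argument.

\medskip
Several ingredients are classical. Formal slow manifolds are reviewed in \cite{MK}. The projection of Section \ref{block} is a superadiabatic projection in the sense of Nenciu \cite{N}, and the invariants of Section \ref{low} are those of Kruskal \cite{Kr}. The energies of Section \ref{high} are modelled on Poho\v{z}aev's functional \cite{P}, and Lemma \ref{density} is a form of the straightening of characteristics used in \cite{BD}. Combining a frequency cut with polynomial bounds on a higher norm is the approach of \cite{BFG,BBGI}.

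\section{Functional setting and Hamiltonian formalism}

\subsection{Sobolev spaces and eigenfunction expansions}
Let $A:=-\Delta+m$ with domain $D(A)=H^2\cap H^1_0$. Weyl's law gives $\lambda_k\asymp k^{2/d}$. For an index $a=(\sigma,k)$, $\sigma=\pm$, we set
$$\bar a:=(-\sigma,k),\qquad\mu_a:=\sigma\omega_k,\qquad\phi_a:=(e_k,i\mu_ae_k).$$
For a complex pair $\zeta=\sum_a\zeta_a\phi_a$ we define
$$|\zeta|_\alpha^2:=\sum_a|\mu_a|^{2\alpha}|\zeta_a|^2.$$
This is a norm on $\cH^\alpha:=D(A^{\alpha/2})\times D(A^{(\alpha-1)/2})$. By elliptic regularity, for integer $\alpha\geq1$ it is equivalent to $\|\cdot\|_\alpha$ on $\cH^\alpha$. Our solutions belong to $\cH^2=D(A)\times H^1_0$, but in general not to $\cH^\alpha$ for large $\alpha$.

\subsection{Hamiltonian formulation and local theory}
Equation \eqref{KG} reads
$$\dt\bu=\cF(\bu):=\cL_0\bu-(0,g(u)),\qquad\cL_0(u,v):=(v,-Au),$$
and $\cL_0\phi_a=i\mu_a\phi_a$. On a small ball of $H^{s_*}\cap H^1_0$, the map $g$ is the $L^2$-gradient of
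$$G(u):=\frac12\int_0^{\|\nabla u\|^2_{L^2}}(\varphi(Q)-1)\,dQ+\int_MF\,dx,$$
with $\varphi\equiv1$ in case (B). On this ball $g(u)\in L^2$ and $g'(u)\in\mathcal L(H^2,L^2)$ depend smoothly on $u$, with bounded derivatives, and vanish at $u=0$. The Taylor coefficients of $g$ are bounded multilinear maps from $H^{l+2}$ to $H^l$ for all $l\geq d$.

The operator $g'(u)$ is symmetric on $D(A)$. By duality and interpolation it maps $D(A^{\alpha/2})$ to $D(A^{\alpha/2-1})$ for $0\leq\alpha\leq2$, with the same bound. This applies also to its Taylor coefficients and remainders. Therefore
\begin{equation}\label{order1}
\cF'(\bu):\cH^\alpha\to\cH^{\alpha-1}\quad\text{is bounded for }0\leq\alpha\leq2.
\end{equation}
For complex $\chi=(v,w)$ consider the Hermitian form
\begin{equation}\label{krein}
q(\chi):=\operatorname{Im}\int_M\bar v\,w\,dx=\sum_a\mu_a|\chi_a|^2,
\end{equation}
which is bounded on $\cH^{1/2}$. The symmetry of $A+g'(u)$ gives
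\begin{equation}\label{cancel}
dq(\chi)\big[\cF'(\bu)\chi\big]=0\qquad\text{for real $\bu$ and all }\chi\in\cH^{3/2}.
\end{equation}

We set $\tn{u}_j:=\sum_{i\leq j}\|\dt^iu\|_{H^{j-i}}$ and use the classical local theory in the following form.

\begin{proposition}\label{LWP}
Let $s\geq s_1\geq s_*$. There are $\delta_0,C>0$, independent of $s$, such that a compatible datum in $H^s\times H^{s-1}$ with $\|\bu_0\|_{s_1}\leq\delta_0$ generates a unique solution $u\in X^s([-1,1])$. On $[-1,1]$ one has $\tn{u}_{s_1}\leq C\|\bu_0\|_{s_1}$, and $\tn{u}_s$ is bounded in terms of $s$ and $\|\bu_0\|_s$.
\end{proposition}

This is the energy method for mixed problems of \cite{DH,Ka}: one differentiates in time, recovers the space derivatives by elliptic regularity, and iterates. The nonlocal coefficient of (A) is estimated as in Lemma \ref{diff} below. That lemma also shows that the highest derivatives enter linearly, which gives the persistence of regularity.

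\subsection{Small divisors}
For a multi-index $\ba=(a_1,\dots,a_j)$, $a_i=(\sigma_i,k_i)$, put $\Omega_\ba:=\sum_i\mu_{a_i}$. We call $\ba$ \emph{balanced} if $\sum_{k_i\in\cC}\sigma_i=0$ for every cluster $\cC$. The next lemma is a variant of estimates in \cite{B03,DS,DI}.

\begin{lemma}\label{NR}
For almost every $m>0$ and every $j$ there are $c,\tau>0$ such that every unbalanced $\ba$ of length $j$ satisfies
$$\operatorname{dist}(\Omega_\ba,\Z)\geq c\,(\max_ik_i)^{-\tau}.$$
\end{lemma}

\begin{proof}
Let $m$ range in a compact interval of $(0,\infty)$. Put $k=\max k_i$, and let $\cC$ be a cluster on which $\ba$ is not balanced. The constants $C$ below are independent of $\ba$. With $x_i=(\lambda_{k_i}+m)^{-1}$ we have
$$\partial_m^l\Omega_\ba=c_l\sum_i\sigma_ix_i^{1/2}x_i^{l-1},\qquad c_l\neq0,\quad l\geq1.$$
The nodes $x_i$ are bounded and $\gtrsim k^{-C}$, and nodes of different clusters are at distance $\gtrsim k^{-C}$. Hence there is a function $h$, with $C^j$ norm $\lesssim k^C$, equal to $x^{-1/2}$ at the nodes of $\cC$ and to $0$ at the other nodes. By Newton's formula, its interpolation polynomial $\sum_{l=1}^jh_lx^{l-1}$ at the nodes has coefficients $\lesssim k^C$. Thus
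$$1\leq\Big|\sum_{k_i\in\cC}\sigma_i\Big|=\Big|\sum_{l=1}^jh_lc_l^{-1}\partial_m^l\Omega_\ba\Big|\lesssim k^C\max_{1\leq l\leq j}|\partial_m^l\Omega_\ba|.$$
The derivatives of orders $1,\dots,j+1$ are bounded. So the interval splits into $\lesssim k^C$ pieces, on each of which one of the first $j$ derivatives has modulus $\gtrsim k^{-C}$.

If $|f^{(l)}|\geq a$ on an interval, then $\{|f|\leq b\}$ has measure at most $C_l(b/a)^{1/l}$. Apply this to $\Omega_\ba-\ell$ for the $\lesssim k^C$ relevant integers $\ell$. The set where $\operatorname{dist}(\Omega_\ba,\Z)\leq k^{-\tau}$ has measure $\lesssim k^{C-\tau/j}$, which is summable over $\ba$ for large $\tau$. By the Borel--Cantelli lemma, almost every $m$ lies in finitely many of these sets. Finally, each $\Omega_\ba$ is analytic and nonconstant, so it is an integer only for countably many $m$.
\end{proof}

From now on $m$ is fixed as in Lemma \ref{NR}.

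\subsection{Low modes and formal series}
Let $N$ be a large parameter. A cluster, and each index in it, is \emph{low} if the cluster contains some $k$ with $\omega_k\leq N$, and \emph{high} otherwise. There are $\lesssim N^d$ low indices, and they satisfy $\omega_k\leq2N$. High indices satisfy $\omega_k>N$. The corresponding $L^2$ projections are $\lo$ and $\hi$. We write
$$B_1\preceq B_2\qquad\text{if}\qquad B_1\leq CN^\tau B_2\ \text{ with $C,\tau$ independent of $N$}.$$

Let $\ba$ be low and of length $j$, so that $|\Omega_\ba|\leq2jN$. Let $b=(+,k)$ be high, and let $b'$ be any index that is not both high and of sign $+$. Then
\begin{equation}\label{div}
|\Omega_\ba-\mu_b|\succeq1,\qquad|\Omega_\ba-\mu_b+\mu_{b'}|\succeq|\mu_b|+|\mu_{b'}|.
\end{equation}
These bounds are immediate when $|\mu_b|$, respectively $|\mu_b|+|\mu_{b'}|$, exceeds $(4j+8)N$. Otherwise Lemma \ref{NR} applies, because $(\ba,\bar b)$ and $(\ba,\bar b,b')$ are unbalanced on the cluster of $b$.

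We identify $y=(y_a)_{a\text{ low}}$ with $\sum y_a\phi_a$. It is real when $y_{\bar a}=\overline{y_a}$. A formal series $S=\sum_\ba S_\ba y^\ba$ with coefficients in a normed space is \emph{admissible} if $\|S_\ba\|\preceq1$, with constants depending on the degree but not otherwise on $\ba$. We denote by $S_j$ or $[S]_j$ its part of degree $j$.

In each degree there are $\preceq1$ monomials. Hence products, derivatives and compositions of admissible series are admissible, and so are the inverses of admissible series that start with the identity. Finally we set $\cD_0:=\sum i\mu_ay_a\partial_a$, where $\partial_a=\partial/\partial y_a$, so that $\cD_0y^\ba=i\Omega_\ba y^\ba$.

\section{Preliminary transformations}
In this section we construct the slow manifold, and we block-diagonalize the equation linearized along it.

\subsection{The slow manifold}
\begin{lemma}\label{slow}
There is a real series $Z=(U,V)=y+\Psi(y)$, with $\Psi$ of degree at least two and $\lo\Psi=0$, such that
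\begin{equation}\label{inv}
\cD Z=\cF(Z),\qquad\text{where}\quad\cD:=\sum_aX_a\partial_a,\quad X:=\lo\cF(Z).
\end{equation}
Its coefficients are pairs of smooth functions vanishing on $\partial M$, and it is admissible in $H^l\times H^l$ for every $l$.
\end{lemma}

\begin{proof}
The low component of \eqref{inv} holds by the definition of $X$. Since $X=\cL_0y-\lo(0,g(U))$, the high component in degree $j\geq2$ is
$$(\cD_0-\cL_0)\Psi_j=-\big[\hi(0,g(U))+(\cD-\cD_0)\Psi\big]_j.$$
The right-hand side involves only $\Psi_2,\dots,\Psi_{j-1}$, and $\lo$ has norm $\preceq1$ from $L^2$ to $H^l$. By induction, the coefficient $(h_1,h_2)$ of $y^\ba$ on the right is smooth, is $\preceq1$ in every $H^l$, and is orthogonal to the low modes. Moreover $h_1$ vanishes on $\partial M$. The equation for $\Psi_\ba=(U_\ba,V_\ba)$ is
$$(A-\Omega_\ba^2)U_\ba=h_2+i\Omega_\ba h_1,\qquad V_\ba=i\Omega_\ba U_\ba-h_1.$$
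By \eqref{div}, $|\omega_k^2-\Omega_\ba^2|\succeq1$ for high $k$. So there is a unique solution $U_\ba\in D(A)$ orthogonal to the low modes, and $\|U_\ba\|_{L^2}\preceq1$. Elliptic regularity and $|\Omega_\ba|\preceq1$ give the bounds in $H^l$. The function $V_\ba$ has the same bounds and vanishes on $\partial M$. Reality follows from uniqueness.
\end{proof}

\subsection{Block diagonalization}\label{block}
Let $\cL:=\cF'(Z)=\cL_0+\cL_1+\dots$, and let $\Pi_0$ be the coordinate projection onto the $\phi_b$ with $b$ high and of sign $+$. We use two classes of operators:
\begin{itemize}
\item $\mathfrak B_0$, those bounded on $\cH^\alpha$ for all $-1<\alpha<2$;
\item $\mathfrak B_1$, those bounded from $\cH^\alpha$ to $\cH^{\alpha-1}$ for all $0<\alpha<2$.
\end{itemize}
Admissibility in a class means admissibility in each of its norms. The class $\mathfrak B_1$ contains $\mathfrak B_0$ and is stable under left and right multiplication by $\mathfrak B_0$. By \eqref{order1} and Lemma \ref{slow}, $\cL$ is admissible in $\mathfrak B_1$. The result of this subsection is the following.

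\begin{proposition}\label{proj}
There is a series $\Pi=\Pi_0+\Pi_1+\dots$, admissible in $\mathfrak B_0$, such that
$$\cD\Pi=[\cL,\Pi],\qquad\Pi\,\partial_aZ=0\quad\text{for every low }a.$$
\end{proposition}

We call an operator \emph{off-diagonal} if its two diagonal blocks with respect to $\Pi_0$ and $\mathrm{Id}-\Pi_0$ vanish. The homological equation for such operators gains one derivative.

\begin{lemma}\label{sylv}
Let $\ba$ be low and of length $j$, and let $S\in\mathfrak B_1$ be off-diagonal with norms $\preceq1$. Then $i\Omega_\ba T-[\cL_0,T]=S$ has an off-diagonal solution $T\in\mathfrak B_0$ with norms $\preceq1$.
\end{lemma}

\begin{proof}
The matrix of $T$ is
$$T_{bb'}=\frac{S_{bb'}}{i(\Omega_\ba-\mu_b+\mu_{b'})}.$$
By \eqref{div}, the denominators have modulus $\succeq|\mu_b|+|\mu_{b'}|$.

There are $\preceq1$ rows and columns of frequency at most $4(j+1)N$, and we estimate them one at a time. Such a column of $S$ lies in $\cH^{\alpha-1}$ for all $\alpha<2$, so the column of $T$ lies in $\cH^\alpha$. Such a row of $S$ is a bounded functional on $\cH^\alpha$ for all $\alpha>0$, so the row of $T$ is bounded on $\cH^{\alpha-1}$. All the norms are $\preceq1$.

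In the two remaining blocks, $b$ and $b'$ have opposite signs. The denominator is then $\pm i(x_b+x'_{b'})$ with $x_b\asymp|\mu_b|$ and $x'_{b'}=|\mu_{b'}|$. For $0<\theta<1$ the function $e^{\theta t}/(1+e^t)$ is in the Schwartz class. Evaluating it at $t=\log(x/x')$ and using Fourier inversion, we find $h_\theta\in L^1(\R)$ such that
$$\frac1{x+x'}=\int_\R h_\theta(\xi)\,x^{-\theta+i\xi}(x')^{\theta-1-i\xi}\,d\xi.$$
Given $-1<\alpha<2$, choose $\theta$ with $0<\alpha+1-\theta<2$. The block of $T$ is an integral, against $h_\theta$, of compositions
$$\cH^\alpha\to\cH^{\alpha+1-\theta}\to\cH^{\alpha-\theta}\to\cH^\alpha.$$
The middle map is a block of $S$, and the outer maps are diagonal and bounded uniformly in $\xi$. This proves the estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proj}]
We look for $T=\mathrm{Id}+T_1+\dots$ and $\cB=\cL_0+\cB_1+\dots$, with $T_j$ off-diagonal and $\cB_j$ commuting with $\Pi_0$, such that
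$$\cD T=\cL T-T\cB.$$
In degree $j$ this reads
$$\cD_0T_j-[\cL_0,T_j]+\cB_j=\big[(\cL-\cL_0)T-(T-\mathrm{Id})(\cB-\cL_0)-(\cD-\cD_0)T\big]_j.$$
The right-hand side involves only lower degrees, and by induction it is admissible in $\mathfrak B_1$. We take its diagonal blocks as $\cB_j$, and obtain $T_j$ from Lemma \ref{sylv}. Then $\Pi:=T\Pi_0T^{-1}$ is admissible in $\mathfrak B_0$. It satisfies $\Pi^2=\Pi$ and, since $\cB$ commutes with $\Pi_0$, also $\cD\Pi=[\cL,\Pi]$.

Differentiating \eqref{inv} gives $\cD\partial_aZ=\cL\partial_aZ-\sum_b(\partial_aX_b)\partial_bZ$. Hence the series $Y_a:=\Pi\partial_aZ$ solve the same system, and $\Pi Y_a=Y_a$. Suppose that they are not all zero, and let $j$ be the lowest degree that occurs. Then $[Y_a]_j$ takes values in the range of $\Pi_0$, and
$$(\cD_0+i\mu_a-\cL_0)[Y_a]_j=0.$$
The first bound in \eqref{div}, applied to the multi-indices $(\ba,a)$, forces $[Y_a]_j=0$ for all $a$. This is a contradiction.
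\end{proof}

\section{Normal form: the low modes}\label{low}
We now show that the flow on the slow manifold preserves the superactions, up to a correction.

\begin{lemma}\label{actions}
For each low cluster $\cC$ there is an admissible series $\tilde J_\cC$, equal to $J_\cC(y)$ up to terms of degree at least three, such that $\cD\tilde J_\cC=0$. The bounds are uniform in $\cC$.
\end{lemma}

\begin{proof}
The vector fields
$$\Theta_\cC:=\sum_{a=(\sigma,k),\,k\in\cC}i\sigma y_a\partial_a$$
generate an action of a torus. The field $y^\ba\partial_b$ is invariant exactly when $(\ba,\bar b)$ is balanced.

We solve $d\Phi\,Y=X\circ\Phi$ with $\Phi=y+\dots$ and $Y=\cL_0y+\dots$. In each degree the equation has the form
$$i(\Omega_\ba-\mu_b)\Phi_{\ba,b}+Y_{\ba,b}=S_{\ba,b},$$
where $S$ is determined by the lower degrees. If $(\ba,\bar b)$ is balanced, we set $Y_{\ba,b}=S_{\ba,b}$ and $\Phi_{\ba,b}=0$. Otherwise we set $Y_{\ba,b}=0$ and divide, using Lemma \ref{NR}. Thus $\Phi$ and $Y$ are admissible, and $Y$ commutes with every $\Theta_\cC$.

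Let $(\hat U,\hat V):=Z\circ\Phi$, so that $Y\hat U=\hat V$ and $Y\hat V=-A\hat U-g(\hat U)$. Consider the one-form $\eta:=\int_M\hat V\,d\hat U\,dx$ in the variables $y$. Since $\hat U$ vanishes on $\partial M$, the Lie derivative of $\eta$ is exact:
$$L_Y\eta=d\Lambda,\qquad\Lambda:=\frac12\int_M\big(\hat V^2-\hat UA\hat U\big)dx-G(\hat U).$$
Denote by $\langle\cdot\rangle$ the average over the torus, which keeps the balanced monomials. It commutes with $d$ and $L_Y$. Hence $I_\cC:=\langle\eta\rangle(\Theta_\cC)$ satisfies
$$YI_\cC=\big(L_Y\langle\eta\rangle\big)(\Theta_\cC)=\Theta_\cC\langle\Lambda\rangle=0.$$
The lowest-order part of $\langle\eta\rangle$ is $\sum_ai\mu_ay_a\,dy_{\bar a}$. So the quadratic part of $I_\cC$ is $2\sum_{k\in\cC}\omega_ky_{(+,k)}y_{(-,k)}=J_\cC(y)$. We take $\tilde J_\cC:=I_\cC\circ\Phi^{-1}$.
\end{proof}

\section{Normal form: the highest order}\label{high}
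The standard energy estimate allows high norms to grow exponentially. The aim of this section is to obtain a polynomial bound. We define the propagation speed $\gamma>0$ by
$$\gamma^2:=\varphi(\|\nabla u\|_{L^2}^2)\ \text{ in case (A)},\qquad\gamma^2:=1+F_{pp}(x,u,u_x)\ \text{ in case (B)},$$
and we set $\beta:=\gamma_t/\gamma$.

\begin{proposition}\label{poly}
For every $s_2>s_*$ there is $\kappa_0=\kappa_0(s_2,d)>0$ with the following property. Let $T\geq1$, and let $u\in X^{s_2+2}([0,T'])$, $T'\leq T$, be a solution with $\|\bu(0)\|_{s_2}\leq1$ and with $\sup_t\|\bu(t)\|_{s_*}$ small enough. In case {\rm(B)}, assume also that there are real functions $\vartheta_\pm(t,x)$ with
\begin{equation}\label{weights}
\|\vartheta_\pm-1\|_{C^1}\leq\tfrac12,\qquad\vartheta_+=\vartheta_-\text{ at }x=0,\pi,\qquad|\dt\vartheta_\pm\pm\partial_x(\gamma\vartheta_\pm)|\leq T^{-1}.
\end{equation}
Then $\|\bu(t)\|_{s_2}\leq CT^{\kappa_0}$ on $[0,T']$, with $C$ independent of $u$, $T$ and $T'$.
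\end{proposition}

Under these assumptions the equation gives $\tn{u}_{s_*}\lesssim\|\bu\|_{s_*}$ and $\tn{u(0)}_{s_2}\lesssim1$. In particular $\gamma$ is close to $1$ in $C^2$. We write $\cP_j$ for any quantity bounded by $C(1+\tn{u}_j)^{D_j}$, where $D_j$ depends only on $j$.

\begin{lemma}\label{diff}
Let $s_*\leq j<s_2$ and $w:=\dt^ju$. Then $w=0$ on $\partial M$ and
\begin{gather}
w_{tt}-\operatorname{div}(\gamma^2\nabla w)=2j\beta w_t+h,\qquad\|h\|_{L^2}\leq\cP_j,\label{weq}\\
\tn{u}_{j+1}\lesssim\|w_t\|_{L^2}+\|\nabla w\|_{L^2}+\cP_j.\label{ell}
\end{gather}
\end{lemma}

\begin{proof}
Write the equation as $u_{tt}=\gamma^2\Delta u+b$. Here $b=-mu-F_u$ in case (A), and $b=F_{px}+F_{pu}u_x-F_u-mu$ in case (B).

We use two elementary bounds. First, consider a product of space-time derivatives of $u$, each of order at most $j$, in which the two highest orders add up to at most $j+3$. Its $L^2$ norm is $\cP_j$, since all the factors but one are bounded by Sobolev embedding. Second, in case (A) we have $|\dt^i\gamma|\leq\cP_j$ for $i\leq j$. Indeed, $\dt^i\|\nabla u\|_{L^2}^2$ is a sum of terms $\langle\dt^{i-l}u,\Delta\dt^lu\rangle$ with $l\leq i/2$.

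Apply $\dt^j$ to the equation. Up to terms of size $\cP_j$ in $L^2$ we obtain
$$w_{tt}=\gamma^2\Delta w+j(\gamma^2)_t\,\Delta\dt^{j-1}u+(F_{ppp}u_{xx}+b_p)w_x,$$
where the last term is present only in case (B). In that case $b_p=F_{ppx}+F_{ppu}u_x$, so the coefficient of $w_x$ is $\partial_x(\gamma^2)$. Moreover, from $\Delta u=\gamma^{-2}(u_{tt}-b)$ we get $\Delta\dt^{j-1}u=\gamma^{-2}w_t$ up to $\cP_j$. This proves \eqref{weq}.

The same identity and elliptic regularity give
$$\|\dt^iu\|_{H^{j+1-i}}\lesssim\|\dt^{i+2}u\|_{H^{j-1-i}}+\cP_j,\qquad 0\leq i\leq j-1.$$
Then \eqref{ell} follows by downward induction on $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{poly}]
Fix $j$ and $w$ as in Lemma \ref{diff}.

\medskip
\noindent{\bf Diagonal terms.}
We construct $E\asymp\|w_t\|_{L^2}^2+\|\nabla w\|_{L^2}^2$ and a function $\psi$, bounded in $C^1$, such that
\begin{equation}\label{Edot}
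\dot E=\int_M\psi\,\big(w_t^2-\gamma^2|\nabla w|^2\big)dx+O\big(T^{-1}E+\cP_j\sqrt E\big).
\end{equation}
In case (A) we take $\rho:=\gamma^{-2j-1}$ and $E:=\rho\int(w_t^2+\gamma^2|\nabla w|^2)$. Since $\rho_t=-(2j+1)\beta\rho$, equation \eqref{weq} gives \eqref{Edot} with $\psi=(2j-1)\beta\rho$.

In case (B) we diagonalize \eqref{weq} by setting $z_\pm:=w_t\mp\gamma w_x$. Then
$$(\dt\pm\gamma\partial_x)z_\pm=\Big((j+\tfrac12)\beta\mp\tfrac12\gamma_x\Big)z_\pm+\Big((j-\tfrac12)\beta\pm\tfrac12\gamma_x\Big)z_\mp+h.$$
Let $\rho_\pm:=(\gamma\vartheta_\pm)^{-2j-1}$ and $E:=\frac12\sum_\pm\int\rho_\pm z_\pm^2$. When we differentiate $E$ and integrate by parts, the boundary terms cancel, because $\rho_+=\rho_-$ and $z_+^2=z_-^2$ at the endpoints. The coefficient of $\frac12z_\pm^2$ is
$$(\dt\pm\gamma\partial_x)\rho_\pm+(2j+1)\beta\rho_\pm=-(2j+1)\frac{\rho_\pm}{\vartheta_\pm}\big(\dt\vartheta_\pm\pm\partial_x(\gamma\vartheta_\pm)\big),$$
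which is $O(T^{-1})$ by \eqref{weights}. Since $z_+z_-=w_t^2-\gamma^2w_x^2$, we get \eqref{Edot} with
$$\psi=\sum_\pm\rho_\pm\Big((j-\tfrac12)\beta\pm\tfrac12\gamma_x\Big).$$

\medskip
\noindent{\bf Off-diagonal terms.}
Multiplying \eqref{weq} by $\psi w$ and integrating, we find
$$\frac d{dt}\int_M\psi\,w\,w_t\,dx=\int_M\psi\,\big(w_t^2-\gamma^2|\nabla w|^2\big)dx+O\big(\cP_j\sqrt E+\cP_j\big).$$
Let $P\geq1$ bound all the quantities $\cP_j$ on $[0,T']$. For a large constant $C$, the modified energy
$$\hat E:=E-\int_M\psi\,w\,w_t\,dx+CP^2$$
is comparable to $E+P^2$. It satisfies $\frac d{dt}\hat E^{1/2}\lesssim T^{-1}\hat E^{1/2}+P$. By Gronwall's lemma and \eqref{ell},
$$\sup_t\tn{u}_{j+1}\lesssim T\Big(1+\sup_t\tn{u}_j\Big)^{D_j}.$$
Induction from $j=s_*$ to $j=s_2-1$ concludes the proof.
\end{proof}

It remains to construct the weights. In case (B), let $\Gamma$ be the series of $\sqrt{1+F_{pp}(x,U,U_x)}$, with $U$ as in Lemma \ref{slow}.

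\begin{lemma}\label{density}
In case {\rm(B)} there are real series $\vartheta_\pm=1+\dots$, admissible in every $C^l([0,\pi])$, such that
$$\cD\vartheta_\pm\pm\partial_x(\Gamma\vartheta_\pm)=0,\qquad\vartheta_+=\vartheta_-\text{ at }x=0,\pi.$$
\end{lemma}

\begin{proof}
Extend $\Gamma$ evenly to $\R/2\pi\Z$. We solve $\cD\vartheta+\partial_x(\Gamma\vartheta)=0$ with continuous coefficients that are smooth on $[0,\pi]$ and on $[-\pi,0]$, and that have zero mean in positive degree. In degree $j\geq1$ the equation is
$$(\cD_0+\partial_x)\vartheta_j=-\big[(\cD-\cD_0)\vartheta+\partial_x((\Gamma-1)\vartheta)\big]_j.$$
By induction the right-hand side is piecewise smooth, admissible and of zero mean.

Clusters are now single modes, so a balanced $\ba$ has $\Omega_\ba=0$. Together with Lemma \ref{NR}, this gives $|\Omega_\ba+\ell|\succeq|\ell|$ for all low $\ba$ and all integers $\ell\neq0$. By Fourier series there is a unique solution of zero mean, with coefficients $\preceq1$ in $H^1(\R/2\pi\Z)$. The differential equation then bounds the higher derivatives on each half of the circle. We set $\vartheta_\pm(x):=\vartheta(\pm x)$.
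\end{proof}

\section{Proof of the main results}
We now combine the previous sections. By time reversal it suffices to consider $t\geq0$.

\subsection{Choice of the parameters}
Given $r$ and $s_1$, set
$$s_2:=6s_1,\qquad\kappa:=r\kappa_0(s_2,d),\qquad R:=2r+\kappa+8,$$
fix an integer $n\geq2R$, and let $N:=\eps^{-\delta}$. Below we use finitely many estimates with the symbol $\preceq$. Their exponents $\tau$ depend on $n$ and $s_1$, but not on $s$, $\delta$ or $\eps$. We choose $\delta\in(0,\frac14]$ so that $\delta\tau\leq\frac14$ for all of them. Then we take
$$s\geq s_0:=\max\{s_2+2,\ 1+n/\delta\}.$$
The multiplicative constants may depend on $s$, and $\eps_0$ is chosen last. Thus $B_1\preceq B_2$ implies $B_1\leq\eps^{-1/2}B_2$.

From now on $Z$, $\Pi$, $\tilde J_\cC$ and $\vartheta_\pm$ denote the truncations at degree $n$ of the series above. We put $X(y):=\lo\cF(Z(y))$ and $\cL(y):=\cF'(Z(y))$. For real $y$ with $|y|\preceq\eps$, the formal identities and Taylor's formula give
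\begin{equation}\label{trunc}
\begin{gathered}
|\cF(Z)-dZ\,X|_1+|\Pi\,\partial_aZ|_{1/2}+|d\tilde J_\cC\,X|\preceq\eps^n,\\
\big|(d\Pi\,X-[\cL,\Pi])\zeta\big|_{1/2}\preceq\eps^n|\zeta|_{3/2}.
\end{gathered}
\end{equation}

Consider a solution with $\|\bu\|_{s_1}\leq N\eps$, and define
$$y:=\lo\bu,\qquad\zeta:=\bu-Z(y).$$
Then $|y|\preceq\eps$, $\zeta\in\cH^2$ and $\lo\zeta=0$. Moreover
\begin{equation}\label{zeta}
\dot y=X(y)+e,\qquad\dot\zeta=\cF(\bu)-\cF(Z)-dZ\,e+\varrho,
\end{equation}
where $e=-\lo(0,g(u)-g(U))$ and $|\varrho|_1\preceq\eps^n$. Since $g'(0)=0$,
\begin{equation}\label{e}
|e|+\|g(u)-g(U)\|_{L^2}\preceq\eps|\zeta|_2.
\end{equation}
We shall also use
\begin{equation}\label{interp}
\|\zeta\|_{s_1}\lesssim|\zeta|_{1/2}^{2/3}\,\|\zeta\|_{s_2}^{1/3}.
\end{equation}
To see this, note that each component $v$ of $\zeta$ lies in $D(A)$, so that $\|v\|_{L^2}\leq\|A^{-1/4}v\|_{L^2}^{4/5}\|Av\|_{L^2}^{1/5}$. Then interpolate between $L^2$ and the ordinary Sobolev norms, using $s_1/s_2=1/6$.

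\subsection{Compatible data are close to the slow manifold}
\begin{lemma}\label{initial}
Under the assumptions of Theorem \ref{main}, $|\zeta(0)|_1\preceq\eps^n$ and $\|\zeta(0)\|_{s_1}\leq\eps^{R+1}$.
\end{lemma}

\begin{proof}
By Proposition \ref{LWP}, on $[0,1]$ we have $\|\bu\|_{s_1}\leq N\eps$ and $\tn{u}_s\lesssim1$. From \eqref{zeta} and \eqref{e},
$$|\zeta|_2=|\cL_0\zeta|_1\leq|\dot\zeta|_1+CN^\tau\big(\eps|\zeta|_2+\eps^n\big).$$
Since $\zeta$ has only high modes, it follows that
\begin{equation}\label{gap}
N|\zeta|_1\leq|\zeta|_2\leq2|\dot\zeta|_1+CN^\tau\eps^n.
\end{equation}

Let $l:=s-1$. The time derivatives of $\bu$ up to order $l$ are bounded in $\cH^1$, and so are those of $y$. The map $Z$ is a polynomial of degree $n$ with admissible coefficients. Hence $|\dt^l\zeta|_1\preceq1$, \emph{with an exponent $\tau$ independent of $l$}.

Put $S:=\sup_{[0,1]}|\zeta|_1$. The Landau--Kolmogorov inequality gives, for $0<h\leq1$,
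$$\sup_{[0,1]}|\dot\zeta|_1\leq C_l\Big(h^{-1}S+h^{l-1}\sup_{[0,1]}|\dt^l\zeta|_1\Big).$$
We choose $h=4C_l/N$ and insert this in \eqref{gap}. The term containing $S$ is absorbed, and we obtain
$$S\preceq N^{-l}+\eps^n\leq2\eps^n.$$
The second claim follows from \eqref{interp}, because $\|\zeta(0)\|_{s_2}\lesssim1$ and $\frac23(n-\frac12)>R+1$.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}
Suppose that the solution exists on $[0,T']$, with $T'\leq T:=\eps^{-r}$, and that on this interval
\begin{equation}\label{boot}
\|\bu\|_{s_1}\leq N\eps,\qquad\|\zeta\|_{s_1}\leq\eps^R.
\end{equation}
By Lemma \ref{initial} this holds for some $T'>0$. We shall improve both bounds.

\medskip
\noindent{\bf 1. The high norm.}
In case (B) we use the weights $\vartheta_\pm(x,y(t))$. The first two conditions in \eqref{weights} hold by Lemma \ref{density}, since $|y|+|\dot y|\preceq\eps$. The same lemma, Taylor's formula and \eqref{zeta} give
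$$|\dt\vartheta_\pm\pm\partial_x(\gamma\vartheta_\pm)|\preceq\eps^n+|e|+\|u-U\|_{C^2}\preceq\eps^R.$$
As $R>r+1$, the third condition holds as well. In both cases Proposition \ref{poly} applies. Since $\|Z(y)\|_{s_2}\preceq\eps$, it yields
\begin{equation}\label{hinorm}
\|\zeta\|_{s_2}\lesssim\eps^{-\kappa}.
\end{equation}

\medskip
\noindent{\bf 2. The distance from the slow manifold.}
By Taylor's formula,
$$|\cF(\bu)-\cF(Z)-\cL\zeta|_1\lesssim\|\zeta\|_{s_1}^2\leq\eps^{2R}.$$
Let $\chi:=\Pi(y)\zeta\in\cH^{3/2}$. From \eqref{zeta},
$$\dot\chi-\cL\chi=\big(d\Pi\,X-[\cL,\Pi]\big)\zeta+(d\Pi\,e)\zeta-\Pi\,dZ\,e+\Pi\big(\cF(\bu)-\cF(Z)-\cL\zeta+\varrho\big).$$
By \eqref{trunc}, \eqref{e} and \eqref{boot}, each term on the right is $\preceq\eps^{2R}$ in $\cH^{1/2}$. By \eqref{cancel}, the term $\cL\chi$ does not contribute to the derivative of $q(\chi)$. Therefore
$$\Big|\frac d{dt}q(\chi)\Big|\preceq\eps^{2R}|\zeta|_{1/2}.$$
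Since $\zeta$ is real and has only high modes, \eqref{krein} gives $q(\Pi_0\zeta)=\frac12|\zeta|_{1/2}^2$. Moreover $\Pi-\Pi_0$ has norm $\preceq\eps$ on $\cH^{1/2}$, so $q(\chi)\asymp|\zeta|_{1/2}^2$. Integrating in time and using Lemma \ref{initial}, we get
$$|\zeta(t)|_{1/2}\leq\eps^{2R-r-1}.$$
By \eqref{interp}, \eqref{hinorm} and the choice of $R$,
\begin{equation}\label{imp1}
\|\zeta(t)\|_{s_1}\lesssim\eps^{\frac23(2R-r-1)-\frac13\kappa}=\eps^{R+2}.
\end{equation}

\medskip
\noindent{\bf 3. The low modes.}
By \eqref{trunc}, \eqref{zeta} and \eqref{e}, we have $|\frac d{dt}\tilde J_\cC(y)|\preceq\eps^R$. Also $|\tilde J_\cC-J_\cC|\preceq\eps^3$ and $R\geq r+3$. Hence
\begin{equation}\label{J}
|J_\cC(y(t))-J_\cC(y(0))|\preceq\eps^3\qquad\text{for every low }\cC.
\end{equation}
Choose one frequency $\omega_\cC$ in each cluster. The frequencies of a cluster are uniformly comparable, and $y$ is a finite sum of eigenfunctions. So, with constants independent of $N$,
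$$\|y\|_{s_1}^2\asymp|y|_{s_1}^2\asymp\sum_{\cC\text{ low}}\omega_\cC^{2s_1-1}J_\cC(y).$$
Furthermore,
\begin{equation}\label{tail}
\|\bu-y\|_{s_1}\leq\|Z(y)-y\|_{s_1}+\|\zeta\|_{s_1}\preceq\eps^2.
\end{equation}
At $t=0$, \eqref{tail} gives $\|y(0)\|_{s_1}\leq2\eps$. Then \eqref{J} gives $\|y(t)\|_{s_1}\lesssim\eps$, and \eqref{tail} at time $t$ gives
\begin{equation}\label{imp2}
\|\bu(t)\|_{s_1}\leq C\eps,
\end{equation}
with $C$ independent of $\eps$.

\medskip
For small $\eps$, the bounds \eqref{imp1} and \eqref{imp2} are strictly better than \eqref{boot}. By continuity and Proposition \ref{LWP}, the solution extends to $[0,\eps^{-r}]$ in the class $X^s$ and satisfies \eqref{imp2} there. Theorem \ref{main} is proved.

Finally, \eqref{tail} gives $\sum_{\cC\text{ high}}J_\cC(\bu)=|\bu-y|_{1/2}^2\preceq\eps^4$. Adding this to the sum of \eqref{J} over the $\preceq1$ low clusters, we obtain Corollary \ref{cor}.\qed

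\end{document}
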